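\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\uw}{\underline w}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[CscK metrics and singular fibres]{Constant scalar curvature K\"ahler metrics on fibrations with singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi\colon X\to B$ be a flat morphism between projective manifolds of any dimensions, with an arbitrary relative polarisation. Suppose the fibres have log terminal singularities and coercive K-energy. We prove that classes on $X$ which make the base large contain constant scalar curvature K\"ahler metrics if the K-energy of $B$, twisted by the CM-line bundle, is coercive, and contain none if it is unstable. This removes the submersion hypothesis from theorems of Fine and Dervan--Sektnan. The proof bounds the K-energy of $X$ from below by an integral of K-energies of smooth fibres.
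\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

By Chen--Cheng \cite{CC}, a K\"ahler class contains a constant scalar curvature K\"ahler (cscK) metric if its K-energy is coercive. The converse holds in the absence of holomorphic vector fields \cite{BDL2}. Coercivity is hard to check, so it is useful to know when it passes from the fibres and base of a fibration to the total space.

Fine \cite{F1,F2} treated holomorphic submersions whose fibres are cscK and have no holomorphic vector fields, under a positivity condition on the CM-line bundle. Dervan--Sektnan \cite{DS1} completed the linear analysis over higher dimensional bases and showed that a twisted cscK metric on the base is enough. Later work allows the fibres to have automorphisms \cite{DS2} or to be suitably semistable \cite{Or}. All these proofs perturb a family of metrics on the fibres, and they need every fibre to be smooth.

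Most fibrations, however, have singular fibres. The results known in that case use the sign of the canonical class and the J-equation. They cover minimal models \cite{JSS,SD,So} and, by work of Hattori, Calabi--Yau fibrations over curves \cite{H2} and certain canonically polarised fibrations over curves \cite{H1}. This article allows singular fibres with no restriction on the canonical class, the polarisation or the dimension of the base.

\subsection{Overview of the results}

Throughout, $\pi\colon X\to B$ is a surjective holomorphic map between compact connected K\"ahler manifolds. Its fibres $X_b$ are connected and all have dimension $n\ge1$, so $\pi$ is flat. Put $m=\dim B\geq 1$ and $N=n+m$. Fix a K\"ahler class $\kappa_B$ on $B$, and a class $\kappa$ on $X$ such that
$$\kappa_r=\kappa+r\pi^*\kappa_B$$
is K\"ahler for large $r$. As in \cite{F2}, the normalised class of the CM-line bundle is
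$$
\alpha=\frac{\pi_*\big[\big((n+1)c_1(K_{X/B})+s\kappa\big)\kappa^n\big]}{(n+1)\,\pi_*\kappa^n},
\qquad
s=-\frac{n\,\pi_*\big(c_1(K_{X/B})\kappa^{n-1}\big)}{\pi_*\kappa^n}.
$$

Let $M_B$ be the K-energy of $\kappa_B$ twisted by $\alpha$, and let $\|u\|$ be minus the Monge--Amp\`ere energy of a potential with $\sup u=0$. (Formulae are in section \ref{estimates}.) Call $M_B$ \emph{coercive} if $M_B\ge c\|\cdot\|-C$ for some $c>0$, and similarly for other K-energies. Call it \emph{unstable} if $M_B(u_i)\le-c\|u_i\|$ for some $c>0$ and some sequence with $\|u_i\|\to\infty$. On a log terminal variety, coercivity is understood on finite energy potentials, as in \cite{PTT}.

\begin{theorem}\label{main}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\pi$ is a submersion and every fibre has coercive K-energy.
\item[(b)] $X$ and $B$ are projective, $\kappa=c_1(L)$, and every fibre is log terminal with coercive K-energy.
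\item[(c)] $X$ and $B$ are projective, every fibre is irreducible and semi-log canonical, and $c_1(K_{X/B})-t\kappa$ is pulled back from $B$ for some $t\ge0$.
\end{enumerate}
If $M_B$ is coercive then, for all large $r$, the K-energy of $\kappa_r$ is coercive and $\kappa_r$ contains a cscK metric. If $M_B$ is unstable then, for all large $r$, $\kappa_r$ contains no cscK metric.
\end{theorem}

The second assertion is an analytic counterpart of an obstruction due to Dervan--Ross \cite{DR}. The condition on the base is often easy to check. (See section \ref{examples}.)

\begin{corollary}\label{cor}
Assume (a), (b) or (c). Suppose either that $\alpha-c_1(B)$ is a non-negative multiple of $\kappa_B$, or that $B=\mathbb P^m$ and $\deg\alpha>0$. Then $\kappa_r$ contains a cscK metric for all large $r$.
\end{corollary}

Case (a) of the corollary contains the main theorem of \cite{F2}. Case (b) applies, for instance, to pencils of cubic surfaces.

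Theorem \ref{main} comes from a statement which refers only to the smooth fibres. Say that the fibres are \emph{stable in the mean} if their K-energies are bounded below, and coercive, with constants that blow up slowly enough at the discriminant. (Definition \ref{def} makes this precise.) The following two results are proved in sections \ref{proof} and \ref{fibres}, and together give Theorem \ref{main}.

\begin{theorem}\label{general}
If the fibres are stable in the mean, the first assertion of Theorem \ref{main} holds. If they are also reduced and irreducible, so does the second.
\end{theorem}

\begin{theorem}\label{criteria}
In each of the cases (a), (b), (c), the fibres are stable in the mean.
\end{theorem}

Some natural cases are left open. Nothing is proved when $M_B$ is neither coercive nor unstable, or when the general fibre has holomorphic vector fields. One would also like to assume only that all fibres are K-semistable and one is coercive. Stability in the mean is a quantitative form of this, but we do not prove that it follows.

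The key step is Theorem \ref{slicing}. Volume is removed gradually from the base by solving an obstacle problem, and the K-energy is shown to drop by at least the K-energy of the fibres removed. Several ingredients are borrowed. The equation of the obstacle problem is of the type studied by Fang--Ma \cite{FM}. Approximating envelopes and entropy by Aubin--Yau equations is due to Berman \cite{Be} and Darvas--Zhang \cite{DZ}. The positivity of fibrewise solutions is a computation of Schumacher \cite{Sc} and P\u aun \cite{Pa}. Lemma \ref{fibre} is in the spirit of \cite{DGG}, and Lemma \ref{open} adapts to any base an argument which Pan--T\^o--Trusiani \cite{PTT} give over a disc.

\section{Energy estimates on a flat fibration}\label{estimates}

\subsection{The functionals}

Standard pluripotential theory is taken from \cite{GZ}. Write $\xi^{[k]}=\xi^k/k!$ and $\chi_u=\chi+dd^cu$, and omit pull-backs. For closed $(1,1)$-forms $\chi,\xi$ on a compact K\"ahler manifold of dimension $d$, put
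$$
E_\chi(u)=\int_0^1\!\!\int u\,\chi_{tu}^{[d]}\,dt,\qquad
E_\chi^\xi(u)=\frac{d}{d\eps}\Big|_{0}E_{\chi+\eps\xi}(u),\qquad
I(u,v)=\int(u-v)(\chi_v^{[d]}-\chi_u^{[d]}).
$$
For $u\le0$ put $\|u\|=-E_\chi(u)$. If $\chi$ is K\"ahler and $u,v$ are bounded and $\chi$-psh, then
\begin{equation}\label{concave}
\int(u-v)\chi_u^{[d]}\le E_\chi(u)-E_\chi(v)\le\int(u-v)\chi_v^{[d]}.
\end{equation}
When $v\le u$, the last term is at most $d+1$ times the middle one. The entropy $\Ent(\mu|\mu')=\int\log(\mu/\mu')\,\mu$ of a measure of mass $V$ satisfies
\begin{equation}\label{gibbs}
\int g\,\mu\le\Ent(\mu|\mu')+V\log\Big(V^{-1}\!\int e^g\mu'\Big).
\end{equation}

After shifting and rescaling $r$, we may fix K\"ahler forms $\omega\in\kappa$ and $\eta\in\kappa_B$ with $\int_{X_b}\omega^{[n]}=\int_B\eta^{[m]}=1$. Put $\chi=\omega+r\eta$ and $V=\int_X\chi^{[N]}=r^m(1+O(1/r))$. Let $B^\circ$ be the set of regular values of $\pi$. Fix a volume form $dV$ of mass one on $X$. For $b\in B^\circ$, define $dV_b$ on $X_b$ by $dV=dV_b\wedge\eta^{[m]}$, and let $Z(b)$ be its mass. The function $J=\omega^{[n]}\wedge\eta^{[m]}/dV$ is locally comparable to the sum of the squared maximal minors of $d\pi$.

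Let $\theta\in c_1(K_{X/B})$ and $\theta_B\in c_1(K_B)$ be the curvature forms determined by $dV$ and $\eta$, and let $a\in\alpha$ be a smooth form. Write $e,e^\theta$ for $E_\omega,E^\theta_\omega$ on a smooth fibre. The K-energies of $X$, $B$ and $X_b$ are
\begin{align*}
M(\phi)&=\Ent(\chi_\phi^{[N]}|V\,dV)+\cN(\phi),&\cN&=E_\chi^{\theta+\theta_B}+s_rE_\chi,\\
M_B(u)&=\Ent(\eta_u^{[m]}|\eta^{[m]})+\cN_B(u),&\cN_B&=E_\eta^{a+\theta_B}+s_BE_\eta,\\
M_b(u)&=\Ent(\omega_u^{[n]}|dV_b)+e^\theta(u)+s\,e(u).
\end{align*}
The constants $s_r,s_B$ make these invariant under adding constants. Expanding in $r$ gives $s_r=s+s_B/r+O(r^{-2})$. Finally, put
$$\hat u(b)=\sup_{X_b}u,\qquad |u|_b=\hat u(b)-e(u|_{X_b}).$$

\begin{definition}\label{def}
Call $h\colon B^\circ\to[0,\infty)$ \emph{moderate} if $e^{qh}$ is integrable for some $q>0$, and \emph{negligible} if it is integrable for every $q>0$. The fibres are \emph{stable in the mean} if the following hold for all $b\in B^\circ$ and all K\"ahler potentials $u$ on $X_b$.
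\begin{enumerate}
\item[(S0)] $h_0=\log(1+Z)$ is negligible.
\item[(S1)] $M_b(u)\ge-h_1(b)$, with $h_1$ negligible.
\item[(S2)] $M_b(u)\ge\delta|u|_b-h_2(b)$, with $\delta>0$ and $h_2$ moderate.
\end{enumerate}
\end{definition}

These conditions depend only on $\pi$ and on $\kappa$ modulo pull-backs. The two inequalities extend to continuous $\omega$-psh functions, because these can be approximated by smooth potentials with convergence of energy and entropy \cite{BDL1}.

We also use Tian's estimate \cite{Ti} in the following form. For $\eta$-psh $u$ and a probability measure $\nu$ on $B$,
\begin{equation}\label{tian}
\int(\sup u-u)\,\nu\le C\Ent(\nu|\eta^{[m]})+C.
\end{equation}

\subsection{Two general lemmas}

In this subsection $\chi$ is any K\"ahler form in dimension $d$. The constants $C$ and $\beta\in(0,1)$ depend only on $d$.

\begin{lemma}\label{holder}
Let all functions be continuous, $\chi$-psh and non-positive, with $\|\cdot\|\le A$. Put $T=\bigwedge_1^d\chi_{u_i}$ and $T'=\bigwedge_1^d\chi_{u_i'}$. The first factor of both may be replaced by a closed form $\xi$ with $-\chi\le\xi\le\chi$. Then
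$$
\Big|\int uT\Big|\le CA,\qquad
\Big|\int(u-v)(T-T')\Big|\le C\min\{I(u,v),\max_iI(u_i,u_i')\}^\beta A^{1-\beta}.
$$
If $v\le u$ and $\Delta=E_\chi(u)-E_\chi(v)$, then $\int(u-v)|T|\le C\Delta^\beta A^{1-\beta}$. The same bound holds for $I(v_1,v_2)$ whenever $v\le v_1,v_2\le u$.
\end{lemma}

\begin{proof}
Lemma 1.9 of \cite{BBEGZ}, applied to the mean of the $u_i$, gives
$$\int d(u-v)\wedge d^c(u-v)\wedge\chi_{u_2}\wedge\dots\wedge\chi_{u_d}\le CI(u,v)^\beta A^{1-\beta}.$$
Change $T$ into $T'$ one factor at a time, integrate by parts and use Cauchy--Schwarz. This gives the second inequality, with a smaller $\beta$. The others follow on taking $T'=\chi_u^d$ and using \eqref{concave}.
\end{proof}

In particular, taking $T'$ with all $u_i'=0$,
\begin{equation}\label{twist}
E_\chi^\xi(u)-E_\chi^\xi(v)=\int(u-v)\,\xi\wedge\chi^{[d-1]}+O\big(I(u,v)^\beta A^{1-\beta}\big),
\end{equation}
and likewise for $E_\chi$.

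\begin{lemma}\label{scale}
Let $u\le0$ be a K\"ahler potential and let $\gamma\ge1$. There is a K\"ahler potential $u'\le\gamma u$ with $\|u'\|\le\gamma^d\int\chi^{[d]}+(d+1)\gamma^{d+1}\|u\|$.
\end{lemma}

\begin{proof}
Solve $\chi_{u'}^{[d]}=\gamma^de^{u'-\gamma u}\chi_u^{[d]}$ by \cite{Ya}. The maximum principle gives $u'\le\gamma u$. Now bound $\int(-u')\chi_{u'}^{[d]}$ by writing $-u'=(\gamma u-u')-\gamma u$ and using $xe^{-x}\le1$.
\end{proof}

\subsection{Consequences of flatness}

Since $\pi$ is equidimensional, a generic linear projection $p$ to $\mathbb C^n$ makes $(p,\pi)$ finite near a given point. So there are finitely many finite branched covers
$$(p_i,\pi)\colon U_i\to\{|\zeta|<4\}\times\{|z_i|<4\},\qquad U_i\subset X,$$
where $z_i$ are coordinates on $B$, such that the sets $U_i'=\{|p_i|<1,|z_i|<1\}$ cover $X$. We may assume that $\omega=dd^c\rho_i$ on $U_i$, with $-C_1\le\rho_i\le0$. Using several projections at each point, we may also assume that on every smooth fibre $\omega^{[n]}\le C\sum_i1_{U_i'}\,p_i^*\mathrm{Leb}$.

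\begin{lemma}\label{fibre}
Let $u$ be continuous and $\omega$-psh on a smooth fibre $X_b$. The following hold with constants independent of $b$ and $u$.
\begin{enumerate}
\item[(i)] The set $\{u\ge\hat u-C\}$ has volume at least $1/C$.
\item[(ii)] If $u\le0$ then $\log\int e^{-\gamma_0u}\omega^{[n]}\le C+C\int(-u)\omega^{[n]}$, where $\gamma_0>0$.
\item[(iii)] For every $\gamma$, $\log\int e^{\gamma(\hat u-u)}\omega^{[n]}\le C_\gamma(1+|u|_b)$.
\item[(iv)] If all fibres are reduced and irreducible, then $\int(\hat u-u)\omega^{[n]}\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose the supremum is attained in $U_i'$. The maximum of $u+\rho_i$ over the sheets of $p_i$ is psh in $\zeta$. It is at most $\hat u$, and at least $\hat u-C_1$ at some point with $|\zeta|<1$. Apply the sub-mean value inequality there.

(ii) The sum $v_i$ of $u+\rho_i$ over the sheets is psh, and lies below $u$ on every sheet. On $\{|\zeta|<3\}$, its $L^1$-norm is at most $C+C\int(-u)\omega^{[n]}$. The mass of $dd^cv_i$ there is at most $C\int\omega_u\wedge\omega^{n-1}$, which is a constant. So on a smaller ball, $v_i$ is the sum of a pluriharmonic function and a psh function with uniformly bounded $L^1$-norm. The first is bounded by $C+C\|v_i\|_{L^1}$, and the uniform Skoda theorem applies to the second.

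(iii) By approximation, $u$ may be taken to be a K\"ahler potential. Apply (ii) to the function $u'\le(\gamma/\gamma_0)(u-\hat u)$ of Lemma \ref{scale}.

(iv) Take $u_j$ on $X_{b_j}$ with $\sup u_j=0$ and $b_j\to b_0$. By (i), the $u_j$ do not tend to $-\infty$ locally uniformly on the regular part of $X_{b_0}$. That set is connected, so they are locally bounded in $L^1$ there. Hence the sums $v_i$ do not tend to $-\infty$ either. Being psh and negative, they are locally bounded in $L^1$.
\end{proof}

\begin{lemma}\label{MT}
Let $\mu$ be a volume form of mass $V$ on $X$, let $0\le\mu'\le\mu$, and let $w$ be continuous and $\chi$-psh. For every $\gamma\ge1$,
$$\int_X(\hat w-w)\mu'\le\gamma^{-1}\Ent(\mu|V\,dV)+C_\gamma\int_B|w|_b\,\pi_*\mu'+C_\gamma V.$$
\end{lemma}

\begin{proof}
Fix $\tau\in(0,1)$ with $J^{-\tau/(1-\tau)}$ integrable. By Lemma \ref{fibre}(iii), the function $g=(\gamma/\tau)(\hat w-w)-C_{\gamma/\tau}(1+|w|_b)$ satisfies $\int e^gJ\,dV\le1$. H\"older's inequality then bounds $\int e^{\tau\max(g,0)}dV$. Now apply \eqref{gibbs} to $\tau\max(g,0)$.
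\end{proof}

\begin{lemma}\label{mixed}
Let $0\le j\le m$ and let $u_0,\dots,u_{m-j}\le0$ be smooth $\eta$-psh functions on $B$. Put $T=\eta_{u_1}\wedge\dots\wedge\eta_{u_{m-j}}$. Then $\int_X(-u_0)T\wedge\omega^{n+j}\le C(1+\max\|u_i\|)$.
\end{lemma}

\begin{proof}
Put $\rho''=A(|p_i|^2+|z_i|^2-4)$, and let $\rho'$ be a regularised maximum of $\rho_i$ and $\rho''$. For $A$ large, $\rho'=\rho_i$ on $U_i'$, and $\rho'-\rho''$ has compact support. So the integral over $U'_i$ is at most $\int(-u_0)T\wedge(dd^c\rho')^{n+j}$, taken over $\{|p_i|^2+|z_i|^2\le6\}$.

By Stokes' theorem, replacing $\rho'$ by $\rho''$ changes this by at most the cohomological constant $C\int_X(\eta+\eta_{u_0})\wedge T\wedge\omega^{n+j-1}$. The new integrand is pulled back by $(p_i,\pi)$, so the integral is at most $C\int_B(-u_0)T\wedge\eta^j$. Apply Lemma \ref{holder}.
\end{proof}

\section{Slicing the K-energy}\label{slice}

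\subsection{Positivity over a measure}

Let $\sigma$ be either zero or a smooth positive volume form on $B$. For a K\"ahler form $g$ on $X$, put
$$
\lambda(g)=\frac{\sigma\wedge g^{[n]}}{g^{[N]}},\qquad
Q_\sigma(g)=g^{[N]}-\sigma\wedge g^{[n]},\qquad
\Theta(g)=g^{[N-1]}-\sigma\wedge g^{[n-1]}.
$$
At critical points of $\pi$ we have $\lambda=0$. Elsewhere $\lambda=\sigma/g_H^{[m]}$, where $g_H(\xi,\bar\xi)$ is the value of $g$ on the lift of $\xi\in TB$ orthogonal to the fibre. This is also the minimum over all lifts, so $g_H$ is concave and increasing in $g$. Hence $\lambda$ is convex and decreasing.

Call $g$ \emph{$\sigma$-positive} if $\lambda(g)\le1$. Take a $g$-unitary frame whose last $n$ vectors lie in $\ker d\pi$. Then $\xi\wedge\Theta(g)=L(\xi)\,g^{[N]}$, where
\begin{equation}\label{L}
L(\xi)=\sum_{i\le m}\xi_{i\bar i}+(1-\lambda)\sum_{i>m}\xi_{i\bar i}.
\end{equation}
So $\Theta\ge0$, and $Q_\sigma$ is increasing, on $\sigma$-positive forms.

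Let $\cS_\sigma$ be the convex set of smooth $u$ for which $\chi_u$ is $\sigma$-positive. The functional
$$F_\sigma(u)=E_\chi(u)-\int_Be(u)\,\sigma$$
has derivative $Q_\sigma(\chi_u)$. It is therefore increasing and concave on $\cS_\sigma$, and on its closure in $C^0$. Let $F_\sigma^\theta$ be its derivative when $\omega$ moves in the direction $\theta$, and put $\cJ_\sigma=F^\theta_\sigma+sF_\sigma$.

\begin{lemma}\label{dominate}
There is a constant $C_0$, independent of $r$ and $\sigma$, with the following property. For each $w$ in the closure of $\cS_\sigma$ there is a smooth function $\psi=\psi(w)$ on $B$ such that $\hat w\le\psi\le\hat w+C_0$, the form $\Omega=(r+C_0)\eta+dd^c\psi$ is K\"ahler, and $\Omega^{[m]}\ge\sigma$.
\end{lemma}

\begin{proof}
We may take $w\in\cS_\sigma$. In coordinates, the inequality $(r\eta+dd^cv)^{[m]}\ge\sigma$ for an $r\eta$-psh function $v$ is equivalent to a family of linear inequalities. There is one for each constant positive Hermitian matrix of determinant one. So the inequality is preserved by maxima and by uniform limits, and for continuous $v$ it extends across proper analytic subsets.

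It holds for the restriction of $w+\rho_i$ to any local section of $\pi$. It therefore holds for the continuous function
$$v_i(b)=\max\{(w+\rho_i)(x):x\in U_i\cap X_b,\ |p_i(x)|\le1\},$$
by first taking the maximum over the sheets of $\{p_i=\zeta\}$, for generic $\zeta$. We have $v_i\le\hat w$. For each $b$, some $i$ has $|z_i(b)|<1$ and $v_i(b)\ge\hat w(b)-C_1$.

Mollify the $v_i$, absorbing the error by increasing $r$ by one. Add fixed non-positive cut-off functions which vanish on $\{|z_i|\le1\}$ and are below $-C_1-4$ on $\{|z_i|\ge2\}$. Then take a regularised maximum and add a constant.
\end{proof}

\subsection{An obstacle problem}

In this subsection $\chi=\omega'+\rho\eta$, where $\omega'$ is any K\"ahler form on $X$, and $\int_B\sigma<\rho^m$. By Yau's theorem on $B$, there is a function $\uw$ with
\begin{equation}\label{sub}
\chi_{\uw}\ge(1+c)\Omega+c\,\omega,\qquad\Omega^{[m]}\geq\sigma,
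\end{equation}
for some $c>0$ and some K\"ahler form $\Omega$ on $B$. In particular, $\lambda(\chi_{\uw})<1$ everywhere. Let $\phi$ be a K\"ahler potential and put $\mu=\chi_\phi^{[N]}$.

\begin{lemma}\label{exist}
For each $k>0$ there is a unique $w\in\cS_\sigma$ with $Q_\sigma(\chi_w)=e^{k(w-\phi)}\mu$. It depends smoothly on the data, decreases as $\sigma$ increases, and equals $\phi$ when $\sigma=0$.
\end{lemma}

\begin{proof}
Uniqueness and monotonicity follow from the maximum principle. The linearisation is invertible by \eqref{L}. So it is enough to prove a priori estimates along the path $t\sigma$, $0\le t\le1$. Comparison with $\uw$ at the extrema of $w-\uw$ bounds $w$.

Put $g=\chi_w$ and $\lambda'=e^{k(w-\phi)}\mu/g^{[N]}$, so that the equation reads $\lambda+\lambda'=1$. Applying $\Delta_\omega$ gives
$$\lambda\Delta_\omega\log\lambda+\lambda'\Delta_\omega\log\lambda'\le0,$$
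where the first term is omitted at zeros of $\lambda$. Let $R_{i\bar j}=\omega^{p\bar q}\mathrm{Rm}(g)_{i\bar jp\bar q}$. Locally, $\lambda$ is a fixed smooth multiple of $t|\Phi|_g^2$, where $\Phi$ is the pull-back of a holomorphic volume form on $B$. The curvature inequality for holomorphic sections gives $\Delta_\omega\log\lambda\ge\sum_{i\le m}R_{i\bar i}-C$. Since $\Delta_\omega w\ge-C$, we also have $\Delta_\omega\log\lambda'\ge\sum_{i\le N}R_{i\bar i}-C$. Hence $L(R)\le C$.

The same curvature inequality, for the identity map $(TX,\omega)\to(TX,g)$, gives
$$i\partial\bar\partial\log\tr_\omega g\ge-R/\tr_\omega g-C\omega.$$
Consider a maximum point of $\log\tr_\omega g+A(\uw-w)$, and assume $\tr_\omega g\ge1$ there. We have $L(g)=m+n\lambda'$ and $L(\Omega)\ge m\lambda^{1/m}$. For $A$ large, \eqref{sub} therefore gives
$$(1+c)m\lambda^{1/m}+\tfrac c2L(\omega)\le m+n\lambda'+\tfrac c2 .$$
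This forces $\lambda'\ge1/C$. It then bounds both $\tr_g\omega$ and $g^{[N]}$, and so bounds $g$, at that point.

Thus $g\le C\omega$ everywhere. Since $\lambda'\le1$, also $g\ge\omega/C$. The equation is now uniformly elliptic, and $\lambda+\lambda'$ is convex in $g$. The complex Evans--Krylov theorem \cite{TWWY} and Schauder estimates complete the proof.
\end{proof}

Define the envelope $P_\sigma\phi=\sup\{u\in\cS_\sigma:u\le\phi\}$. By a \emph{path} we mean an increasing, piecewise affine family $\sigma_t$, $0\le t\le T$, with $\sigma_0=0$ and $\int\sigma_T<\rho^m$.

\begin{lemma}\label{envelope}
The function $P_\sigma\phi$ lies in the closure of $\cS_\sigma$, and depends continuously on the data in the smooth families below. It has the following properties.
\begin{enumerate}
\item[(i)] If $u\le\phi$ is smooth over $B^\circ$ and $\chi_u$ is $\sigma$-positive there, then $u\le P_\sigma\phi$.
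\item[(ii)] The measure $\mu_\sigma=Q_\sigma(\chi_{P_\sigma\phi})$ satisfies $0\le\mu_\sigma\le\mu$ and decreases as $\sigma$ increases. Moreover $\int(\phi-P_\sigma\phi)\mu_\sigma=0$.
\item[(iii)] Along a path,
$$E_\chi(\phi)=F_{\sigma_T}(P_{\sigma_T}\phi)+\int_0^T\!\!\int_Be(P_{\sigma_t}\phi)\,\dot\sigma_t\,dt.$$
\item[(iv)] Replace $(\chi,\phi)$ by $(\chi+\eps\theta,\phi+\eps f)$, with $f\ge0$ smooth. The lower right derivative of $F_\sigma(P_\sigma\phi)$ at $\eps=0$ is at least $F^\theta_\sigma(P_\sigma\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_k\le\phi$ be the solutions of Lemma \ref{exist}, and arrange that $\uw\le\phi$. Given $u\in\cS_\sigma$ with $u\le\phi$, put $u'=(1-1/k)u+\uw/k$. Convexity of $\lambda$ gives $Q_\sigma(\chi_{u'})\ge k^{-N-1}\mu/C$. Evaluating the equation at a minimum of $w_k-u'$ shows that $w_k\ge u'-C(\log k)/k$ for $k\geq 2$. Hence
$$0\le P_\sigma\phi-w_k\le C(\log k)/k,$$
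uniformly in the parameters. This proves the first sentence, and (ii) follows by letting $k\to\infty$.

For (i), take a quasi-psh function $\ell\le0$ on $B$ which is smooth on $B^\circ$ and has poles along the complement. Repeat the argument with $\uw$ replaced by $\uw+c'\ell$, for $c'$ small. The minimum is then attained over $B^\circ$.

Finally, the mass of $Q_\sigma(\chi_{w_k})$ does not depend on $k$. Differentiating the equation in a parameter and integrating gives
$$\int\dot w_k\,Q_\sigma(\chi_{w_k})=\int\dot\phi\,Q_\sigma(\chi_{w_k})+O(1/k).$$
Hence $\partial_tF_{\sigma_t}(w_k)=-\int e(w_k)\dot\sigma_t+O(1/k)$ and $\partial_\eps F_\sigma(w_k)\ge F^\theta_\sigma(w_k)-O(1/k)$. Integrate in the parameter and let $k\to\infty$.
\end{proof}

\subsection{The slicing inequality}

Return to $\chi=\omega+r\eta$.

\begin{theorem}\label{slicing}
Let $\phi$ be a K\"ahler potential and put $f=\log(1+\chi_\phi^{[n]}\wedge\eta^{[m]}/dV)$. For any path, the envelopes $w_t=P_{\sigma_t}\phi$ satisfy
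$$\int_Xf\,\chi_\phi^{[N]}+\cJ_0(\phi)\ \ge\ \cJ_{\sigma_T}(w_T)+\int_0^T\!\!\int_BM_b(w_t)\,\dot\sigma_t\,dt.$$
\end{theorem}

\begin{proof}
Here constants may depend on all the data, but not on $b$, $t$ or $\eps$. Put $\chi^\eps=\chi+\eps\theta$, with $\eps>0$ small. Its fibres have volume $V_\eps=1-s\eps+O(\eps^2)$, and we write $e_\eps$ for their energy. Let $w_t^\eps$ be the envelope of $\phi+\eps f$ with respect to $\chi^\eps$ and $\sigma_t$.

Write down Lemma \ref{envelope}(iii) for $w_t^\eps$ and divide by $V_\eps$. Subtract the same identity for $w_t$, divide by $\eps$ and use Lemma \ref{envelope}(iv). By Fatou's lemma, it remains to show that
$$d_\eps=\eps^{-1}\big(e_\eps(w_t^\eps)/V_\eps-e(w_t)\big)$$
satisfies $d_\eps\ge-C(1+h_0)$ and $\liminf d_\eps\ge M_b(w_t)$.

For smooth $u$, define $v=T_\eps u$ by solving on each smooth fibre
$$(\chi^\eps_v)^{[n]}=e^{(v-u)/\eps}\,dV_b.$$
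The function $v$ is smooth over $B^\circ$. The operator $T_\eps$ is monotone and commutes with constants, so it extends to continuous $u$. We claim that
\begin{equation}\label{claim}
w_t^\eps\ge T_\eps w_t-C\eps^2 .
\end{equation}
By approximation and Lemma \ref{envelope}(i), it is enough to take $u\in\cS_{\sigma_t}$ with $u\le\phi$, and to show that $v\le\phi+\eps f+C\eps^2$ and that $g=\chi^\eps_v$ is $\sigma_t$-positive.

At a maximum of $v-\phi-\eps f$ on $X_b$ we have $e^{(v-u)/\eps}dV_b\le(1+C\eps)\chi_\phi^{[n]}$. This gives the upper bound.

For the positivity, the equation says that $g=\chi_u+\eps\varrho$, where $\varrho=dd^c\log g^{[n]}$ is the curvature of $K_{X/B}$. Restrict to a disc in $B$ with coordinate $z$. At a given point, choose normal coordinates on the fibre in which $\partial_z$ is orthogonal to the fibre. Then
$$
\Delta g_H=\sum g_{z\bar z p\bar p}-\sum|g_{z\bar qp}|^2-\sum|g_{z\bar q\bar p}|^2
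\le\sum g_{p\bar pz\bar z}-\sum|g_{p\bar qz}|^2=(\log\det g_{p\bar q})_{z\bar z},
$$
where $\Delta$ is the Laplacian of the fibre. So $g_H-\eps'\Delta g_H\ge(\chi_u)_H$ as Hermitian forms on $T_bB$, with $\eps'>0$. The minimum principle gives $g_H>0$. It also gives $\tr_\Omega g_H\ge m$ for every positive form $\Omega$ on $T_bB$ with $\Omega^{[m]}=\sigma_t$. Hence $g_H^{[m]}\ge\sigma_t$, which proves \eqref{claim}.

Now work on one fibre. Put $w=w_t$, $v=T_\eps w$ and $\mu_\eps=(\chi^\eps_v)^{[n]}$. Choose $A$ with $A\omega+\theta\ge0$, so that $w'=(1-A\eps)w$ is $\chi^\eps$-psh. By \eqref{concave} and the equation,
$$e_\eps(v)\ge e_\eps(w')+\eps\Ent(\mu_\eps|dV_b)+A\eps\int w\,\mu_\eps .$$
Also $e_\eps(w')=e(w)+\eps e^\theta(w)-A\eps\int w\,\omega_w^{[n]}+O(\eps^2)$. Together with \eqref{claim}, these give
$$V_\eps d_\eps\ge\Ent(\mu_\eps|dV_b)+e^\theta(w)+s\,e(w)+A\int w\,(\mu_\eps-\omega_w^{[n]})-C\eps .$$
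Jensen's inequality now gives $d_\eps\ge-C(1+h_0)$.

As $\eps\to0$, $T_\eps w\to w$ uniformly on the fibre. For K\"ahler potentials this is the maximum principle, and the general case follows by approximation. So $\mu_\eps\to\omega_w^{[n]}$ weakly, and lower semicontinuity of entropy finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{proof}

Assume that the fibres are stable in the mean. Fix an integer $K\ge2$, and take $r$ large in terms of $K$. \emph{In this section, inequalities hold up to additive constants which may depend on $r$, $K$ and $\gamma$ but not on $\phi$; these are not written.} Multiplicative constants never depend on $r$, and depend on $K$ or $\gamma$ only where indicated. The symbol $o(\cdot)$ refers to $r\to\infty$ with $K$ fixed, uniformly in $\phi$.

\subsection{Removing the base in stages}

Let $\phi$ be a K\"ahler potential with $\sup\phi=-2C_0$. Put $\mu=\chi_\phi^{[N]}$, $\nu=\pi_*\mu$, $w_\sigma=P_\sigma\phi$ and
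$$
H=\Ent(\mu|V\,dV),\quad H_B=\Ent(\nu|V\eta^{[m]}),\quad D=\int(\hat\phi-\phi)\mu,\quad\Lambda=\frac{\|\phi\|}r+H_B .
$$
The aim is to show that $M(\phi)\ge c\Lambda$.

Define a path on $[0,K]$ inductively by
$$\sigma_0=0,\qquad\nu_j=\pi_*\mu_{\sigma_j},\qquad\sigma_t=\sigma_j+\tfrac12(t-j)\nu_j\quad(j\le t\le j+1),$$
and write $w_t=w_{\sigma_t}$. Then $\nu_j\le\nu_0=\nu$, and $\sigma_j$ has mass $(1-2^{-j})V$. The measure $\sigma^*=(1+2^{-K})\sigma_K$ is at most $K\nu$, and its mass is less than $r^m$. Only measures $\sigma\le\sigma^*$ will be used.

The $\nu_j$ need not be smooth, but they lie in $L^2$ by (S0). In the definition of the path we replace each by a smooth positive form of the same mass, very close to it in $L^2$. By Ko\l odziej's estimate \cite{Ko}, all the potentials below are bounded independently of this choice, and the $h_i$ lie in $L^2$. So the replacement can be made to change each integral by less than one. We suppress it from the notation.

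Put $R=r+C_0$, and use a superscript $+$ for quantities defined with $\chi^+=\omega+R\eta$. Since $\eta\le\chi/r$, Lemma \ref{holder} gives
\begin{equation}\label{plus}
0\le E(u)-E^+(u)\le C\|u\|/r
\end{equation}
for $\chi$-psh $u\le0$. Similarly, if $u$ and $z$ have size at most $A$, replacing $\chi_u^{[N]}$ by $(\chi_u^+)^{[N]}$ changes the integral of $z$ by $O(A/r)$.

Let $\psi_0=\psi(\phi)+C_0$. For every $w=w_\sigma$, both $\phi$ and $\psi(w)$ lie between $w$ and $\psi_0\le0$. Put $\Delta(w)=E^+(\psi_0)-E^+(w)$. By \eqref{concave},
\begin{equation}\label{delta}
\Delta(\phi)\le D+C\|\phi\|/r .
\end{equation}

If $\psi=R\varphi\le0$ with $\varphi$ smooth and $\eta$-psh, then expanding in powers of $R$ and using Lemma \ref{mixed} gives
\begin{equation}\label{base}
R^{m+1}\|\varphi\|\le\|\psi\|^+\le CR^{m+1}\|\varphi\|,\qquad
\cN(\psi)=V\cN_B(\varphi)+O(r^{m-1}\|\varphi\|).
\end{equation}
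To check the last formula, group the terms of $\cN(\psi)$ by the number of factors $R\eta_{t\varphi}$. With $m$ factors, the coefficient is $s_r-s=s_B/r+O(r^{-2})$. With $m-1$ factors it is $\theta_B+\pi_*(\theta\wedge\omega^{[n]}+s\,\omega^{[n+1]})$, up to terms of lower order. By Varouchas \cite{Va}, the direct image of the $(n+1)$-st power of a K\"ahler form under a flat map has continuous potentials. So this current differs from $\theta_B+a$ by $dd^c$ of a bounded function, which contributes a bounded error. Lemma \ref{mixed} bounds all the other terms.

\begin{lemma}\label{size}
Let $w=w_\sigma$.
\begin{enumerate}
\item[(i)] $\|w\|\le C_Kr\Lambda$.
\item[(ii)] Along any path $\sigma'_t$ ending at $\sigma$, $\iint|w_{\sigma'_t}|_b\,\dot\sigma'_t\,dt\le D+C\|w\|/r$.
\item[(iii)] $\int(\hat\phi-\hat w)\nu-D\le E(\phi)-E(w)\le\int(\hat\phi-\hat w)\sigma+(n+1)\int|w|_b\,\sigma$.
\end{enumerate}
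\end{lemma}

\begin{proof}
(i) Let $\eta_{u}^{[m]}$ be proportional to $\sigma^*$, with $\sup u=0$. By \eqref{tian}, $V\|u\|\le C_KH_B$. Choose $\tau=\tau(K)>0$ with $(1-\tau)^mr^m\ge\int\sigma^*$. Take $\phi'\le\phi/\tau$ from Lemma \ref{scale}. Then $\tau\phi'+(1-\tau)ru$ belongs to $\cS_\sigma$ and lies below $\phi$, hence below $w$. Now use concavity of $E$ and Lemma \ref{mixed}.

(ii) Apply Lemma \ref{envelope}(iii) to $(\chi^+,\psi_0)$. The envelope of $\psi_0$ at time $t$ lies above $\psi(w_{\sigma'_t})$, and so above $\hat w_{\sigma'_t}$. Therefore
$$E^+(\psi_0)\ge F_\sigma^+(w)+\iint\hat w_{\sigma'_t}\,\dot\sigma'_t\,dt .$$
Subtract the identity for $(\chi,\phi)$. Since $F_\sigma-F_\sigma^+=E-E^+$, the claim follows from \eqref{plus} and \eqref{delta}.

(iii) Use \eqref{concave}. For the upper bound, Lemma \ref{envelope}(ii) gives $\int(\phi-w)\chi_w^{[N]}=\int(\phi-w)\,\sigma\wedge\chi_w^{[n]}$.
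\end{proof}

\subsection{The remainder}

Write $\cN=\cJ_0+\cJ'$, where $\cJ'=E^{\theta_B}+(s_r-s)E$.

\begin{lemma}\label{remainder}
Let $w=w_\sigma$ and $\psi=\psi(w)$. Then
$$\big|\cJ_\sigma(w)+\cJ'(\phi)-\cN(\psi)\big|\le C\int(\hat w-w)\mu_\sigma+\frac Cr\Delta(w)^\beta\|w\|^{1-\beta}.$$
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{lip}
|\cJ_\sigma^+(\psi)-\cJ^+_\sigma(w)|\le C\int(\psi-w)\,Q_\sigma(\chi_w^+).
\end{equation}
By approximation we may suppose $w\in\cS_\sigma$. Put $g_\tau=(1-\tau)\chi_w^++\tau\chi_\psi^+$. The left side is at most $C\int_0^1(q_1+q_2)\,d\tau$, where
$$q_1(\tau)=\int(\psi-w)\,\omega\wedge\Theta(g_\tau),\qquad q_2(\tau)=\int(\psi-w)\,Q_\sigma(g_\tau).$$

If $\tau\ge\frac12$ and $x>-\frac12$, then $g_\tau+x\omega$ is $\sigma$-positive. So at each point of $X$, the polynomial $x\mapsto Q_\sigma(g_\tau+x\omega)$ is non-negative and increasing on $(-\frac12,0]$. Its derivative at $0$ is therefore at most $C$ times its value, which gives $q_1\le Cq_2$ on $[\frac12,1]$. As $q_1$ is a non-negative polynomial of degree less than $N$, we have $\int_0^1q_1\le C\int_{1/2}^1q_1$. Finally, $\int_0^1q_2=F_\sigma^+(\psi)-F^+_\sigma(w)\le q_2(0)$ by concavity. This proves \eqref{lip}.

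Since $\psi$ is constant on fibres, $\cJ_\sigma(\psi)=\cJ_0(\psi)$. It remains to replace $\chi^+$ by $\chi$ on both sides of \eqref{lip}, and $\cJ'(\psi)$ by $\cJ'(\phi)$. Each error is an integral of $\psi-w$ or $\psi-\phi$ against a product of forms. Every such product contains a factor $\eta$, $\theta_B$ or $s_r-s$, and so gains a factor $C/r$. Both functions are at most $\psi_0-w$ in absolute value, so Lemma \ref{holder} applies.
\end{proof}

\begin{lemma}\label{compare}
Let $V\eta_u^{[m]}=\nu$ with $\sup u=0$. If $w=w_\sigma$ satisfies $\Delta(w)=o(r\Lambda)$, then $\cN(\psi(w))=V\cN_B(u)+o(\Lambda)$.
\end{lemma}

\begin{proof}
Write $\psi=\psi(w)=R\varphi$. By \eqref{tian}, \eqref{base} and Lemma \ref{size}(i), both $\|u\|$ and $\|\varphi\|$ are at most $C_K\Lambda/V$. For $z=u$ or $z=\varphi$, Lemmas \ref{holder} and \ref{mixed} give
$$R\int z\,\nu=\int Rz\,(\chi_\psi^+)^{[N]}+o(r\Lambda)=RV\int z\,\eta_\varphi^{[m]}+o(r\Lambda).$$
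Hence $I(u,\varphi)=o(\Lambda/V)$.

Now apply \eqref{twist} to $\cN_B$. The linear term pairs $u-\varphi$ with a fixed smooth measure of total mass zero, so it is bounded. Conclude by \eqref{base}.
\end{proof}

The next lemma shows that the first stage of the path controls how far $\phi$ is from being constant on fibres. Put $G=\int_0^1\!\int_B|w_t|_b\,\dot\sigma_t\,dt$.

\begin{lemma}\label{strict}
If $M(\phi)\le\Lambda$, then $H+D\le C(G+\Lambda)$.
\end{lemma}

\begin{proof}
Lemma \ref{remainder} with $\sigma=0$, together with \eqref{base}, gives $|\cN(\phi)|\le C(D+\Lambda)$. So $H\le C(D+\Lambda)$.

Choose $t_0\in[\frac12,1]$ and $t_1\in[0,4^{-m}/2]$ with $\int|w_{t_i}|_b\,\nu\le CG$. As $\sigma_{t_0}\le\nu/2$, Lemma \ref{size}(iii) gives
$$\int(\hat\phi-\hat w_{t_0})\nu\le2D+CG.$$
The function $\frac34\phi+\frac14w_{t_0}$ lies in the closure of $\cS_{\sigma_{t_1}}$, and hence below $w_{t_1}$. On each fibre, average it over the set given by Lemma \ref{fibre}(i) for $\phi$. This shows that $\hat w_{t_1}\ge\frac34\hat\phi+\frac14\hat w_{t_0}-C|w_{t_0}|_b$. By Lemma \ref{MT},
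$$D\le\int(\hat\phi-\hat w_{t_1})\nu+\int(\hat w_{t_1}-w_{t_1})\mu\le\tfrac12D+C_\gamma G+H/\gamma .$$
Take $\gamma$ large and combine this with the bound on $H$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $M_B$ is coercive. We may assume $M(\phi)\le\Lambda$.

Disintegrate $\mu$ over $\nu$, and apply \eqref{gibbs} on each fibre to the function $f$ of Theorem \ref{slicing}. Since $\int e^fdV_b=1+Z(b)$, this gives
$$H\ge H_B+\int f\mu-\int h_0\,\nu .$$
By Lemma \ref{size}(ii), there is a time $T\in[1,K]$ with $\int|w_T|_b\,\dot\sigma_T\le C(D+\|w_K\|/r)/K$. By Lemma \ref{envelope}(ii), $\pi_*\mu_{\sigma_T}\le2\dot\sigma_T$. Apply Theorem \ref{slicing} up to time $T$, then Lemmas \ref{remainder} and \ref{MT}. For every $\gamma\geq 1$, the result is
\begin{equation}\label{master}
\begin{split}
M(\phi)\ge{}&H_B+\cN(\psi(w_T))-\int h_0\,\nu+\int_0^T\!\!\int_BM_b(w_t)\,\dot\sigma_t\,dt\\
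&-\frac C\gamma H-\frac{C_\gamma}K\Big(D+\frac{\|w_K\|}r\Big)-\frac Cr\Delta(w_K)^\beta\|w_K\|^{1-\beta}.
\end{split}
\end{equation}
This will be used twice.

\emph{Step 1: a rough bound.} Use (S2) for $t\le1$ and (S1) afterwards. By \eqref{gibbs}, $\int h_i\,\nu\le CH_B$. With Lemma \ref{size}(i) and \eqref{base}, inequality \eqref{master} becomes
$$\Lambda\ge\delta G-\frac C\gamma H-\frac{C_\gamma}KD-C_{K,\gamma}\Lambda .$$
Fix $\gamma$, and then $K$, so large that Lemma \ref{strict} gives $G\le C\Lambda$. It follows that
\begin{equation}\label{rough}
H+D\le C\Lambda .
\end{equation}
This estimate does not involve $K$, which is now arbitrary again. Moreover, by \eqref{tian} applied to $\psi_0/R$,
$$\|\phi\|\le\int(-\phi)\mu\le D+\int(-\psi_0)\nu\le D+CrH_B.$$
So for large $r$,
\begin{equation}\label{lambda}
\Lambda\le CH_B .
\end{equation}

\emph{Step 2: the envelopes stay close to $\phi$.} We prove by induction on $j\le K$ that
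\begin{equation}\label{induct}
\int z\,\sigma_j=(1-2^{-j})\int z\,\nu+o(r\Lambda),\qquad\Delta(w_j)=o(r\Lambda),
\end{equation}
where $z$ is any of the functions $\psi(w_\sigma)$. For $j=0$ this follows from \eqref{delta} and \eqref{rough}.

Assume both statements for $j-1$. We have $\sigma_j=\frac12\sigma_{j-1}+\frac12\pi_*\chi_{w_{j-1}}^{[N]}$. By Lemma \ref{holder}, $\int z\,\chi_{w_{j-1}}^{[N]}=\int z\,\nu+o(r\Lambda)$. This gives the first statement for $j$.

Next, apply Lemma \ref{size}(ii) to the path $t\sigma_j$. It gives $t\in[1,1+2^{-K}]$ such that $w=w_{t\sigma_j}$ satisfies $\int|w|_b\,\sigma_j\le C_K\Lambda$. Put $y=\int(\hat\phi-\hat w)\nu\ge0$. The first statement and Lemma \ref{size}(iii) give
$$y-C\Lambda\le E(\phi)-E(w)\le(1-4^{-K})\,y+o(r\Lambda).$$
Hence $y$ and $E(\phi)-E(w)$ are $o(r\Lambda)$. Since $w\le w_j$, the second statement follows from \eqref{plus} and \eqref{delta}.

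\emph{Step 3: the sharp bound.} By Step 2, $\|w_K\|\le2r\Lambda$ for large $r$, and Lemma \ref{compare} applies to $w_T$. Use only (S1) in \eqref{master}. As $h_0$ and $h_1$ are negligible, \eqref{gibbs} gives $\int(h_0+Kh_1)\nu\le H_B/K$. With \eqref{rough} we obtain
$$M(\phi)\ge VM_B(u)-\Big(\frac C\gamma+\frac{C_\gamma}K+o(1)\Big)\Lambda ,$$
where $u$ is as in Lemma \ref{compare}.

Since $|\cN_B(u)|\le C\|u\|$, coercivity of $M_B$ gives $H_B\le CVM_B(u)$. By \eqref{lambda}, $VM_B(u)\ge2c\Lambda$ for some fixed $c>0$. Choose $\gamma$, then $K$, then $r$ large. Then $M(\phi)\ge c\Lambda\ge c\|\phi\|/r$. So $M$ is coercive, and $\kappa_r$ contains a cscK metric by \cite{CC}.

\emph{The second assertion.} Let $u$ be a member of a destabilising sequence for $M_B$. By Yau's theorem, solve
$$\chi_\phi^{[N]}=V\big((1-\tau)\,\omega^{[n]}\wedge\eta_u^{[m]}+\tau\,dV\big).$$
As $\tau\to0$, $\phi$ stays bounded by \cite{Ko}, and $\nu\to V\eta_u^{[m]}$ in $L^2$. So for small $\tau$ we may use $V\eta_u^{[m]}$ as the smoothing of $\nu$. We have $H\le H_B$, because $J$ is bounded, and $D$ is bounded by Lemma \ref{fibre}(iv). As in \eqref{lambda}, $\Lambda\le CH_B\le CV\|u\|$.

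Lemmas \ref{remainder} and \ref{compare} with $\sigma=0$ now give
$$M(\phi)\le V\big(M_B(u)+o(1)\|u\|\big).$$
For large $r$, $M$ is therefore unbounded below. A cscK metric would minimise it \cite{BB}, so none exists.
\end{proof}

\section{Stability of the fibres}\label{fibres}

This section proves Theorem \ref{criteria}.

\begin{lemma}\label{volume}
Let $X$ and $B$ be projective. If all fibres are semi-log canonical, then (S0) holds. If all fibres are log terminal, then $\int_{X_b}J^{-\eps}dV_b\le C$ for some $\eps>0$ and all $b\in B^\circ$.
\end{lemma}

\begin{proof}
Blow up the Jacobian ideal of $\pi$ and apply semistable reduction \cite{ALT}. This gives an alteration $B'\to B$ and a modification $X'\to X\times_BB'$, with $X'$ and $B'$ smooth. In local coordinates $(x,y)$, the map $X'\to B'$ has the form $t_i=x_{i0}\cdots x_{ik_i}$, $1\le i\le m$. The pull-back of $J$ is comparable to $|s_F|^2$, where $s_F$ defines an effective divisor $F$. The fibres are reduced and generically smooth, so $F$ is exceptional and vertical.

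Let $F'$ be the difference between $K_{X'/B'}$ and the pull-back of $K_{X/B}$. Its horizontal part is effective. A vertical prime divisor $P$ dominates a divisor $W\subset B'$, and has multiplicity one over it. So its coefficient in $F'$ is its log discrepancy for the pair $(X\times_BB',X\times_BW)$. By inversion of adjunction \cite{Ka,KM}, over the generic point of $W$ this pair is log canonical in the first case, and purely log terminal in the second. Thus $F'\ge0$.

Locally, $dV_b$ is at most $C|s_{F'}|^2\,|dy|^2\prod_i\prod_{j\ge1}|dx_{ij}/x_{ij}|^2$. Hence $Z\le C\prod_i(1+|\log|t_i||)^n$. This lies in every $L^q$, which gives (S0).

In the second case, every exceptional vertical divisor has positive coefficient in $F'$. Two non-exceptional branches over $W$ cannot meet, since blowing up their intersection would give log discrepancy zero. For small $\eps$, the divisor $F'-\eps F$ is therefore effective and, after renumbering, positive along each $\{x_{ij}=0\}$ with $j\ge1$. This makes the integral bounded.
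\end{proof}

\begin{lemma}\label{open}
In cases (a) and (b), there are $\delta>0$ and $C$ such that $M_b\ge\delta|\cdot|_b-C$ for all $b\in B^\circ$.
\end{lemma}

\begin{proof}
It is enough to work near one fibre $X_0$. Let its K-energy $M_0$ be coercive with slope $2\delta$. Suppose there are $b_j\to0$ and potentials $u_j$, with supremum zero, such that $M_{b_j}(u_j)\le\delta|u_j|_{b_j}-j$. Since $M_b\ge-C(1+|\cdot|_b)$, we have $|u_j|_{b_j}\to\infty$.

Fix a large number $A$. The K-energy is convex along the geodesic from $0$ to $u_j$ \cite{BB}. So this geodesic contains a continuous $v_j$ with
$$\sup v_j=0,\qquad e(v_j)=-A,\qquad M_{b_j}(v_j)\le\delta A+C .$$
The measures $\mu_j=\omega_{v_j}^{[n]}$ then have bounded entropy. Pass to a subsequence so that $\mu_j\to\mu$ weakly, and $v_j\to v$ in $L^1_{\mathrm{loc}}$ over the regular part of $X_0$. By normality, $v$ extends to an $\omega$-psh function. By Lemma \ref{fibre}(i), $\sup v\ge-C$, with $C$ independent of $A$.

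By Lemmas \ref{fibre}(iii) and \ref{volume}, $\int e^{-\gamma v_j}dV_{b_j}$ is bounded for every $\gamma$. Also, small neighbourhoods of the singular set of $X_0$ have uniformly small $dV_{b_j}$-measure. The inequality $xy\le x\log x+e^y$ then shows that $v_j\mu_j$ is uniformly integrable. By Egorov's theorem, $\int v_j\mu_j\to\int v\mu$.

Approximate $v$ from above by a decreasing sequence of smooth functions which extend to be $\omega$-psh on nearby fibres. In case (a) this is Demailly's regularisation. In case (b) it follows from the extension theorem of \cite{CGZ}. Given $\eps>0$, take a member $z$ of the sequence with $\int(z-v)(\mu+\omega^{[n]})<\eps$.

On $X_{b_j}$, for large $j$, we then have $I(v_j,z)<\eps$ and, by \eqref{concave}, $|e(z)-e(v_j)|<\eps$. By Lemma \ref{holder} and \eqref{twist}, both $e^\theta(z)-e^\theta(v_j)$ and $\int g\,(\mu_j-\omega_z^{[n]})$ are $O(\eps^\beta)$, for any smooth $g$. Let $j\to\infty$ and then $\eps\to0$. It follows that $v$ has finite energy, $e(v)=-A$, $\omega_v^{[n]}=\mu$ and $e^\theta(v_j)\to e^\theta(v)$.

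Entropy is lower semicontinuous, so $2\delta A-C\le M_0(v)\le\delta A+C$. This is false for large $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criteria}]
Condition (S0) is clear in case (a), and otherwise follows from Lemma \ref{volume}. In cases (a) and (b), Lemma \ref{open} gives (S1) and (S2).

In case (c),
$$e^\theta(u)+s\,e(u)=t\Big(e(u)-\int u\,\omega_u^{[n]}\Big)+O(1)\ge-C .$$
So $M_b(u)\ge\Ent(\omega_u^{[n]}|dV_b)-C\ge-h_0(b)-C$, which is (S1). By \eqref{gibbs} and parts (ii) and (iv) of Lemma \ref{fibre},
$$\Ent(\omega_u^{[n]}|dV_b)\ge\gamma_0|u|_b-C+\min_{X_b}\log J .$$
By the \L ojasiewicz inequality, $\min_{X_b}J$ is bounded below by a power of the distance from $b$ to the discriminant. This gives (S2).
\end{proof}

\section{Examples}\label{examples}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose $\alpha-c_1(B)=t\kappa_B$ with $t\in\mathbb R$. Up to a bounded term,
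$$M_B(u)=\Ent(\eta_u^{[m]}|\eta^{[m]})+t\Big(E_\eta(u)-\int u\,\eta_u^{[m]}\Big).$$
The bracket is non-negative and coercive. For $t\ge0$, \eqref{tian} shows that $M_B$ is coercive.

On $\mathbb P^m$ the untwisted K-energy is bounded below. Twisting by a class of positive degree adds a positive multiple of the bracket, so $M_B$ is again coercive.
\end{proof}

Let $X\subset\mathbb P^{n+1}\times\mathbb P^m$ be a smooth hypersurface of bidegree $(d,k)$, flat over $\mathbb P^m$, and let $L$ be the hyperplane bundle of $\mathbb P^{n+1}$. The formula for $\alpha$ gives
$$\deg\alpha=\frac{k(n+2)(d-1)}{d(n+1)},$$
which is positive for $d\ge2$ and $k\ge1$. So Corollary \ref{cor} applies whenever the fibres satisfy (b) or (c).

Take first a general pencil of cubic surfaces, so that $X$ is the blow-up of $\mathbb P^3$ along the base curve. Each singular fibre has a single node. All the fibres are K\"ahler--Einstein with finite automorphism group \cite{OSS}, and hence have coercive K-energy \cite{DG}. So $\kappa_r$ contains a cscK metric for all large $r$. Here $\deg\alpha=8/9$, so $\alpha-c_1(B)$ is negative. Thus both the submersion hypothesis and the positivity hypothesis of \cite{F2} fail.

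For a higher dimensional base, take a general net of cubic threefolds. Its members have at worst $A_1$ and $A_2$ singularities, so they are GIT stable \cite{Al}, and K\"ahler--Einstein by \cite{LX}. Case (b) applies again, and gives cscK metrics on a fivefold fibred over $\mathbb P^2$. Finally, for $n\ge2$ and $d\ge n+2$, the total space of a general net of hypersurfaces is covered by case (c). When $d=n+2$, this is a Calabi--Yau fibration over $\mathbb P^2$ whose canonical bundle is not nef.

\end{document}
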